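% Claude. Autonomous unpublished manuscript
\documentstyle{amsppt}
\magnification=1200
\NoRunningHeads

\topmatter
\title
Almost Disjointness and Bounding Numbers of $\omega_1$
\endtitle

\abstract
Let ${\frak b}_\kappa$ and ${\frak a}_\kappa$ be the bounding number and the
almost disjointness number of a regular cardinal $\kappa$. The inequality
${\frak b}_\kappa \leq {\frak a}_\kappa$ always holds, and for $\kappa=\omega$
it can be strict. Raghavan and Shelah proved that for $\kappa>\omega$ the two
numbers agree whenever ${\frak b}_\kappa=\kappa^+$, and asked whether they can
differ at any uncountable $\kappa$. We prove, from a measurable cardinal, the
consistency of CH together with ${\frak b}_{\omega_1}<{\frak a}_{\omega_1}$.
\endabstract
\endtopmatter

\document

Let $\kappa$ be a regular cardinal. For $f,g\:\kappa\to\kappa$ write $f<^*g$ if
$f(\alpha)<g(\alpha)$ for all large enough $\alpha<\kappa$. The bounding number
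${\frak b}_\kappa$ is the least size of a $<^*$-unbounded family of such
functions, and the dominating number ${\frak d}_\kappa$ is the least size of a
$<^*$-cofinal one. Two subsets of $\kappa$ are almost disjoint if their
intersection is bounded in $\kappa$. The almost disjointness number
${\frak a}_\kappa$ is the least size of a maximal almost disjoint subfamily of
$[\kappa]^\kappa$, where only families with at least $\kappa$ members are counted.
The following is known about these cardinals.

\proclaim{Facts} Let $\kappa$ be regular. \newline
1. $\kappa^+\leq{\frak b}_\kappa\leq{\frak d}_\kappa\leq 2^\kappa$ and
${\frak b}_\kappa\leq{\frak a}_\kappa\leq 2^\kappa$ (see [CS], [BHZ]). \newline
2. ${\frak b}_\omega<{\frak a}_\omega$ is consistent ([S1], see also [B]), and so
is ${\frak d}_\omega<{\frak a}_\omega$ ([S2]). \newline
3. If $\kappa>\omega$ and ${\frak d}_\kappa=\kappa^+$, then
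${\frak a}_\kappa=\kappa^+$ ([BHZ]). \newline
4. If $\kappa>\omega$ and ${\frak b}_\kappa=\kappa^+$, then
${\frak a}_\kappa=\kappa^+$ ([RS]).
\endproclaim

Raghavan and Shelah [RS] asked whether ${\frak b}_\kappa<{\frak a}_\kappa$ is
consistent for some regular $\kappa>\omega$. To our knowledge the question has
remained open. Fact 4 rules out an analogue of the model of [S1]. The template
iteration of [S2] adds dominating reals along an ill-founded order, whereas $<^*$
is well-founded when $\kappa>\omega$.

Our use of a delta system parallels that of Landver [L], who makes some Baire numbers large while
keeping others small. To refute a name for an unwanted object, he chooses a great
many conditions, each making one decision about it, thins them out to a delta
system, and shows that $\kappa$ many of the decisions can hold together. The lemma
behind this, which he credits to Miller, first prepares conditions inside an
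elementary submodel. It then runs a decreasing $\kappa$-sequence below a supposed
counterexample, and a stationary set argument finds a stage at which the sequence
extends one of the prepared conditions. We give an argument of a similar shape for an iteration of
almost disjoint forcing, and obtain the following.

\proclaim{Theorem}
Assume CH. Let $\theta$ be a measurable cardinal, and let $\lambda>\theta$ satisfy
$\lambda^{<\lambda}=\lambda$. Then some $\sigma$-closed $\aleph_2$-c.c\. partial
order forces
$$
{\frak b}_{\omega_1}=\theta<{\frak a}_{\omega_1}=2^{\omega_1}=\lambda.
$$
In particular, if ZFC is consistent with a measurable cardinal, then it is
consistent with CH $+$ ${\frak b}_{\omega_1}<{\frak a}_{\omega_1}$.
\endproclaim

This answers the question of [RS]. The last sentence of the Theorem follows from
the rest because GCH is consistent with a measurable cardinal [Si2]. We do not know
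whether $\omega_1$ can be replaced by a larger regular cardinal.

The forcing destroys all small maximal almost disjoint families in the obvious way,
so the work lies in keeping ${\frak b}_{\omega_1}$ small. This is done in Lemma 2.
The conditions of our delta system cannot simply be united, as they can in [L],
since they put constraints on each other. The new step is the Claim in the proof of
Lemma 2, where pressing down and a descent through the coordinates take the place
of $\diamondsuit$.

Several other ingredients are borrowed. The iterands are the almost disjoint forcing
of [JS], moved up to $\omega_1$. End extensions of countable models by means of a
measure are a standard tool for Chang's conjecture ([S3], Chapter XII), and Lemma
1(4) is the complete embedding of a partial order into its ultrapower that is used
in [S2]. The conclusion of Lemma 2, and its last step, are modelled on Silver's
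argument against Kurepa trees [Si1]. Conditions that force many members of a given
sequence into the generic filter are used to avoid dominating reals in [M] and [Me].

\definition{Definition}
By recursion on $\beta\leq\lambda$ we define partial orders $P_\beta$. At each stage
$\beta<\lambda$ we are given an ordinal $\nu_\beta$ and $P_\beta$-names
$\dot B^\beta_\eta$, for $\eta<\nu_\beta$, for subsets of $\omega_1$.

A condition $p\in P_\beta$ is a function on a countable subset of $\beta$, with
values $p(\alpha)=(s^p_\alpha,F^p_\alpha)$, where $s^p_\alpha\in{}^{<\omega_1}2$ and
$F^p_\alpha$ is a countable subset of $\nu_\alpha$. We call $s^p_\alpha$ the stem and
$F^p_\alpha$ the side set at $\alpha$. We put $q\leq p$ if $dom(q)\supset dom(p)$
and for every $\alpha\in dom(p)$:
\roster
\item"(i)" $s^q_\alpha\supset s^p_\alpha$ and $F^q_\alpha\supset F^p_\alpha$;
\item"(ii)" if $\eta\in F^p_\alpha$, $\xi\notin dom(s^p_\alpha)$ and
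$s^q_\alpha(\xi)=1$, then
$q\restriction\alpha\Vdash_{P_\alpha}\xi\notin\dot B^\alpha_\eta$.
\endroster
Let $P=P_\lambda$. We say that $P$ is {\it $\theta$-tame\/} if, whenever
$\nu_\beta\geq\theta$ and $\eta<\eta'<\nu_\beta$, it is forced by $P_\beta$ that
$\dot B^\beta_\eta\cap\dot B^\beta_{\eta'}$ is countable. Nothing is required when
$\nu_\beta<\theta$.

A set $X\subset{}^{\omega_1}2$ is {\it thin\/} if $\{x\restriction\alpha:x\in X\}$
is countable for every $\alpha<\omega_1$.
\enddefinition

Induction on $\beta$ shows that $\leq$ is transitive on $P_\beta$. We shall use four
elementary properties of $P$.

(A) If $q\leq p$, then $q\restriction\beta\leq p\restriction\beta$. If $r\in P_\beta$
and $r\leq p\restriction\beta$, then $r\cup(p\restriction[\beta,\lambda))$ extends
both $r$ and $p$. So $P_\beta$ is a complete suborder of $P$.

(B) Adding new coordinates to a condition, enlarging its side sets, and appending
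zeros to its stems all produce extensions, because clause (ii) does not apply.

(C) If $g\subset P$ is countable and downward directed, let $\bigwedge g$ be the
condition obtained by taking unions of stems and of side sets at each coordinate.
Then $(\bigwedge g)\restriction\beta\leq p\restriction\beta$ for all $p\in g$, by
induction on $\beta$. Indeed, each instance of (ii) is already witnessed by some
member of $g$ below $p$. In particular $P$ is $\sigma$-closed.

(D) Under CH, $P$ is $\aleph_2$-c.c. Among any $\aleph_2$ conditions the delta system
lemma gives two that have the same stems on their common coordinates, and these are
compatible by (B).

From now on we assume CH, and fix a nonprincipal $\theta$-complete ultrafilter $U$ on
$\theta$, to which ``almost all'' refers. Let $\chi$ be a large regular cardinal. By
a {\it model\/} we mean a countable elementary submodel of $H(\chi)$ that contains
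$U$, $P$ and the sequence of ordinals and names defining $P$. An {\it $N$-generic
filter\/} is a filter on $P\cap N$ that meets every dense open subset of $P$ belonging
to $N$. For a model $N$ and $\gamma<\theta$ let
$$
N[\gamma]=\{f(\gamma): f\in N \text{ is a function with domain }\theta\}.
$$
By the Tarski--Vaught test, this is the least model that includes $N\cup\{\gamma\}$.

\proclaim{Lemma 1}
Let $N$ be a model and let $\gamma\in\bigcap(U\cap N)$. Then:
\roster
\item $\gamma\notin N$.
\item If $\nu\in N\cap\theta$, then $N[\gamma]\cap\nu\subset N$.
\item If $M\subset N$ is a model, then $M[\gamma]\cap N=M$.
\item Every $N$-generic filter is included in an $N[\gamma]$-generic filter.
\endroster
\endproclaim

\demo{Proof of Lemma 1}
A subset of $\theta$ that lies in $N$ belongs to $U$ exactly when it contains
$\gamma$. This gives (1), as $U$ is nonprincipal.

For (2), let $f\in N$ and $f(\gamma)<\nu$. Then $f(\alpha)<\nu$ for almost all
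$\alpha$, so $f$ is constant on a set in $U$. The constant value belongs to $N$, and
hence it is $f(\gamma)$.

For (3), let $f\in M$ and suppose that $a=f(\gamma)\in N$. The set
$\{\alpha:f(\alpha)=a\}$ lies in $N$ and contains $\gamma$, so it is in $U$. Thus $a$
is definable from $f$ and $U$, and $a\in M$.

For (4), let $g$ be $N$-generic. Call $p\in P\cap N[\gamma]$ admissible if it is
compatible with every member of $g$. The empty condition is admissible. We show that
if $p$ is admissible and $D\in N[\gamma]$ is dense open, then $p$ has an admissible
extension in $D$.

Write $p=\bar p(\gamma)$ and $D=\bar D(\gamma)$ with $\bar p,\bar D\in N$, where all
values of $\bar p$ are conditions and all values of $\bar D$ are dense open sets. Let
$R\in N$ be the set of all $q\in P$ that satisfy one of the following.
\roster
\item"(a)" $q$ is incompatible with $\bar p(\alpha)$ for almost all $\alpha$.
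\item"(b)" There is $\bar p'\:\theta\to P$, with $\bar p'(\alpha)\leq\bar p(\alpha)$
and $\bar p'(\alpha)\in\bar D(\alpha)$ for all $\alpha$, such that each $q'\leq q$ is
compatible with $\bar p'(\alpha)$ for almost all $\alpha$.
\endroster
The set $R$ is open. To see that it is dense, take $q$ for which (a) fails. Choose
$\bar p'(\alpha)\leq\bar p(\alpha)$ in $\bar D(\alpha)$ in such a way that
$\bar p'(\alpha)\leq q$ for almost all $\alpha$. Suppose that no extension of $q$
satisfies (b) with this $\bar p'$. Then there is a maximal antichain below $q$, each
member of which is incompatible with almost all $\bar p'(\alpha)$. By (D) it has size
at most $\aleph_1<\theta$. So some $\bar p'(\alpha)\leq q$ is incompatible with all of
its members, which is absurd.

Now take $q\in g\cap R$. As $q$ is compatible with $\bar p(\gamma)$, (a) fails. So (b)
holds, with a witness $\bar p'\in N$. Every $q'\in g$ below $q$ is compatible with
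almost all $\bar p'(\alpha)$, and therefore with $\bar p'(\gamma)$. Since $g$ is
directed, $\bar p'(\gamma)$ is the required admissible extension.

We can thus choose a decreasing $\omega$-sequence of admissible conditions that meets
every dense open set in $N[\gamma]$. It generates an $N[\gamma]$-generic filter. For
each $q\in g$, some term of the sequence is either below $q$ or incompatible with $q$,
and admissibility excludes the latter. So this filter includes $g$.
\qed
\enddemo

\proclaim{Lemma 2}
If $P$ is $\theta$-tame, then $P$ forces that every thin set has size less than
$\theta$.
\endproclaim

\demo{Proof of Lemma 2}
Suppose that $p^*$ forces that the $\dot x_\gamma$, for $\gamma<\theta$, are distinct
members of ${}^{\omega_1}2$ and form a thin set. We first prepare a delta system of
conditions.

Take a model $N_0$ containing $p^*$ and $\langle\dot x_\gamma:\gamma<\theta\rangle$,
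and an $N_0$-generic filter $g_0$ with $p^*\in g_0$. Put $\delta=N_0\cap\omega_1$. By
recursion on $i<\omega_1$, choose $\gamma_i\in\bigcap(U\cap N_i)$, put
$N_{i+1}=N_i[\gamma_i]$, and use Lemma 1(4) to extend $g_i$ to an $N_{i+1}$-generic
filter $g_{i+1}$. At limit stages take unions. Let $N=\bigcup_{i<\omega_1}N_i$ and
$g=\bigcup_{i<\omega_1}g_i$. By Lemma 1, the $\gamma_i$ are distinct and
$N\cap\omega_1=\delta$.

For finite $u\subset\omega_1$, let $M_u$ be the least model that includes
$N_0\cup\{\gamma_i:i\in u\}$. If $u\subset i$, then $M_u\subset N_i$ and
$M_{u\cup\{i\}}=M_u[\gamma_i]$. So Lemma 1 gives, for finite $u\subset i$,
$$
M_{u\cup\{i\}}\cap N_i=M_u, \tag1
$$
$$
\text{if }\beta\in\lambda\cap M_u\text{ and }\nu_\beta<\theta,\text{ then }
\nu_\beta\cap M_{u\cup\{i\}}\subset M_u. \tag2
$$

The set $g\cap M_u$ is an $M_u$-generic filter. Indeed, let $A\in M_u$ be a maximal
antichain. By (D), $M_u$ contains a map $e$ from $\omega_1$ onto $A$. The member of
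$A\cap g$ lies in $N$, so it is $e(\alpha)$ for some $\alpha<\delta$, and it lies in
$M_u$. It follows that $g\cap M_u$ meets every dense open set in $M_u$. To see that it
is directed, apply this to the set of conditions that either extend two given members
of $g\cap M_u$ or are incompatible with one of them.

Put $q_u=\bigwedge(g\cap M_u)$, and for $\beta\in\lambda\cap N$ let $s_\beta$ be the
union of the stems at $\beta$ of the members of $g$. Countable members of $M_u$ are
subsets of $M_u$. Hence (B) and genericity show that $s_\beta\in{}^\delta2$ and
$$
dom(q_u)=\lambda\cap M_u,\qquad q_u(\beta)=(s_\beta,\ \nu_\beta\cap M_u). \tag3
$$
In particular $q_v\leq q_u\leq p^*$ whenever $u\subset v$.

Next suppose that $\beta\in\lambda\cap M_u$, that $\nu_\beta\geq\theta$, and that
$\eta,\eta'\in\nu_\beta\cap M_u$ are distinct. By tameness and (A), there are densely
many $p$ such that $p\restriction\beta$ forces a specific countable bound on
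$\dot B^\beta_\eta\cap\dot B^\beta_{\eta'}$. One such $p$ lies in $g\cap M_u$, and its
least bound is in $M_u\cap\omega_1=\delta$. Therefore
$$
q_u\restriction\beta\Vdash\dot B^\beta_\eta\cap\dot B^\beta_{\eta'}\subset\delta. \tag4
$$

\proclaim{Claim}
Every $r\leq q_\emptyset$ is compatible with $q_{\{i\}}$ for uncountably many $i$.
\endproclaim

Assume that $r\leq q_\emptyset$ is incompatible with $q_{\{i\}}$ for all $i>i^*$. We
construct an increasing sequence $\langle i_\alpha:\alpha<\omega_1\rangle$ of countable
ordinals above $i^*$, and a decreasing sequence $\langle r_\alpha:\alpha<\omega_1\rangle$
of conditions. Write $E_\alpha=\{i_{\alpha'}:\alpha'<\alpha\}$. The requirements are as
follows.
\roster
\item"(I)" $r_0=r$, and $r_\alpha=\bigwedge\{r_{\alpha'}:\alpha'<\alpha\}$ for limit
$\alpha$.
\item"(II)" If $u\subset E_\alpha$ is finite and $\beta\in\lambda\cap M_u$, then
$\beta\in dom(r_\alpha)$, $s_\beta\subset s^{r_\alpha}_\beta$ and
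$\nu_\beta\cap M_u\subset F^{r_\alpha}_\beta$.
\item"(III)" If $u\subset E_\alpha$ is finite and $v=u\cup\{i_\alpha\}$, then either
$r_{\alpha+1}\leq q_v$, or there is a triple $(\beta,\eta,\xi)$ such that
$$
\gather
\beta\in\lambda\cap M_u,\qquad \eta\in\nu_\beta\cap M_v,\qquad \xi\geq\delta,\qquad
s^{r_\alpha}_\beta(\xi)=1,\\
r_{\alpha+1}\restriction\beta\leq q_v\restriction\beta,\qquad
r_{\alpha+1}\restriction\beta\Vdash\xi\in\dot B^\beta_\eta.
\endgather
$$
In the second case we fix such a triple and say that it {\it blocks\/} $v$.
\endroster
Requirement (II) holds at $0$ because $r\leq q_\emptyset$, and it persists at limits.

Suppose that $r_\alpha$ is given. Choose $i=i_\alpha$ above $i^*$ and above all members
of $E_\alpha$, so large that $dom(r_\alpha)\cap N\subset N_i$. By (1), for every finite
$u\subset E_\alpha$,
$$
dom(r_\alpha)\cap M_{u\cup\{i\}}\subset M_u. \tag5
$$
Form $r^+$ from $r_\alpha$ by doing the following for all finite $u\subset E_\alpha$
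and all $\beta\in\lambda\cap M_{u\cup\{i\}}$. If $\beta\notin dom(r_\alpha)$, add the
coordinate $\beta$ with stem $s_\beta$. In either case, add
$\nu_\beta\cap M_{u\cup\{i\}}$ to the side set at $\beta$. Only countably much is added,
and $r^+\leq r_\alpha$ by (B). By (5) and (II), the stem of $r^+$ at each of these
coordinates $\beta$ extends $s_\beta$. So every extension of $r^+$ satisfies (II) for
$E_{\alpha+1}$.

We now treat the countably many sets $v=u\cup\{i\}$ one after another, going down from
$r^+$. Let $r'\leq r^+$ be the condition reached when the turn of $v$ comes. If
$r'\leq q_v$, we do nothing. Otherwise, by (3) and (II), it is clause (ii) of the
Definition that fails. Let $\beta\in dom(q_v)$ be the least coordinate at which it
fails. Then $r'\restriction\beta\leq q_v\restriction\beta$, and there are
$\eta\in\nu_\beta\cap M_v$ and $\xi\geq\delta$ such that $s^{r'}_\beta(\xi)=1$ and
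$r'\restriction\beta$ does not force $\xi\notin\dot B^\beta_\eta$.

Since $r'\leq r^+$ and $\eta\in F^{r^+}_\beta$, we must have
$\xi\in dom(s^{r^+}_\beta)$. The coordinates that were added to $r_\alpha$ have stems
of length $\delta$. Hence $\beta\in dom(r_\alpha)$ and $s^{r_\alpha}_\beta(\xi)=1$, and
$\beta\in M_u$ by (5). Using (A), extend $r'$ below $\beta$ so as to force
$\xi\in\dot B^\beta_\eta$. Both alternatives of (III) persist under extension, so we
may let $r_{\alpha+1}$ be a lower bound of all the conditions obtained. This completes
the construction.

Let $E=\{i_\alpha:\alpha<\omega_1\}$. For finite $v\subset E$, put $b(v)=\beta$ if $v$
is blocked by $(\beta,\eta,\xi)$, and put $b(v)=\lambda$ otherwise. Thus
$b(\emptyset)=\lambda$. For every $\beta'\leq\lambda$ we have
$$
\beta'\leq b(v)\iff r_\alpha\restriction\beta'\leq q_v\restriction\beta'
\text{ for all large enough }\alpha. \tag6
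$$
The implication from left to right is given by (III) and $r\leq q_\emptyset$. For the
converse, suppose that $(\beta,\eta,\xi)$ blocks $v$ and $\beta<\beta'$. If the right
side held, then by clause (ii) a late $r_\alpha\restriction\beta$ would force
$\xi\notin\dot B^\beta_\eta$. But it forces the opposite.

Call a pair $(u,S)$ {\it bad\/} if $u\subset E$ is finite, $S$ is a stationary set of
countable limit ordinals, and for every $\alpha\in S$,
$$
u\subset E_\alpha\quad\text{and}\quad b(u\cup\{i_\alpha\})<b(u).
$$
By our assumption on $r$, each $\{i_\alpha\}$ is blocked. So there is a bad pair with
$u=\emptyset$. Fix a bad pair $(u,S)$ for which $b(u)$ is as small as possible.

For $\alpha\in S$, let $(\beta_\alpha,\eta_\alpha,\xi_\alpha)$ be the triple that blocks
$u\cup\{i_\alpha\}$. The stem of $r_\alpha$ at $\beta_\alpha$ takes the value $1$ at
$\xi_\alpha$. By (I), the same is true of $r_\rho$ for some $\rho<\alpha$. By pressing
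down, one $\rho$ works for stationarily many $\alpha$, and the stems of $r_\rho$ have
only countably many entries. So there are $\beta$, $\xi$ and a stationary $S'\subset S$
such that $\beta_\alpha=\beta$ and $\xi_\alpha=\xi$ for all $\alpha\in S'$. Notice that
$\beta\in M_u$, $\beta<b(u)$ and $\xi\geq\delta$.

For $\alpha\in S'$ we have $\eta_\alpha\notin M_u$. Otherwise $\eta_\alpha$ is in the
side set of $q_u$ at $\beta$. By (6), for all large $\alpha'$ we have
$r_{\alpha'}\restriction(\beta+1)\leq q_u\restriction(\beta+1)$. Then
$r_{\alpha'}\restriction\beta$ forces $\xi\notin\dot B^\beta_{\eta_\alpha}$, contrary to
(III).

This has two consequences. First, $\nu_\beta\geq\theta$, by (2). Second, if
$\alpha<\alpha'$ are in $S'$, then $\eta_\alpha\neq\eta_{\alpha'}$. For
$\eta_\alpha\in N_{i_{\alpha'}}$, while $\eta_{\alpha'}\notin N_{i_{\alpha'}}$ by (1).

Let $\alpha=\min S'$ and $u'=u\cup\{i_\alpha\}$, so that $b(u')=\beta$. Take any
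$\alpha'\in S'\setminus\{\alpha\}$ and put $v=u'\cup\{i_{\alpha'}\}$. The model $M_v$
contains $\beta$, $\eta_\alpha$ and $\eta_{\alpha'}$. So by (4),
$$
q_v\restriction\beta\Vdash
\dot B^\beta_{\eta_\alpha}\cap\dot B^\beta_{\eta_{\alpha'}}\subset\delta.
$$
On the other hand, by (III), every late term of our sequence, restricted to $\beta$,
forces that $\xi$ belongs to this intersection. Since $\xi\geq\delta$, no such
restriction extends $q_v\restriction\beta$. By (6), $b(v)<\beta=b(u')$.

Thus $(u',S'\setminus\{\alpha\})$ is bad, and $b(u')<b(u)$. This contradicts the choice
of $(u,S)$, and the Claim is proved.

It remains to apply the Claim. For $i<\omega_1$ and $\alpha<\delta$, some member of
$g\cap M_{\{i\}}$ decides $\dot x_{\gamma_i}(\alpha)$. So there is $t_i\in{}^\delta2$
such that
$$
q_{\{i\}}\Vdash\dot x_{\gamma_i}\restriction\delta=t_i.
$$
If $i\neq i'$, then some member of $g\cap M_{\{i,i'\}}$ decides the least point at which
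$\dot x_{\gamma_i}$ and $\dot x_{\gamma_{i'}}$ differ, and this point is below $\delta$.
As $q_{\{i,i'\}}$ extends that member as well as $q_{\{i\}}$ and $q_{\{i'\}}$, we get
$t_i\neq t_{i'}$.

Since $P$ is $\sigma$-closed and $q_\emptyset\leq p^*$, there are $r\leq q_\emptyset$
and a countable $T\subset{}^\delta2$ such that $r$ forces
$\dot x_\gamma\restriction\delta\in T$ for all $\gamma<\theta$. Then $r$ is compatible
with $q_{\{i\}}$ only if $t_i\in T$, which happens for only countably many $i$. This
contradicts the Claim.
\qed
\enddemo

\demo{Proof of the Theorem}
We shall have $\nu_\beta<\lambda$ for all $\beta$. Hence all conditions will come from
a fixed set of size $\lambda$, namely the set of countable partial functions from
$\lambda$ to ${}^{<\omega_1}2\times[\lambda]^{\leq\omega}$. By (D), a nice name for a
subset of $\omega_1$ is a set of at most $\aleph_1$ pairs $(\check\xi,p)$, with
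$\xi<\omega_1$ and $p$ in this fixed set. There are $\lambda^{<\lambda}=\lambda$
sequences of length less than $\lambda$ of such sets of pairs. List these sequences in
order type $\lambda$, each one cofinally often.

At stage $\beta$, if the $\beta$-th entry of the list is not a sequence of
$P_\beta$-names, put $\nu_\beta=0$. If it is a sequence
$\langle\dot C_\eta:\eta<\nu\rangle$ of $P_\beta$-names, put $\nu_\beta=\nu$. When
$\nu<\theta$, let $\dot B^\beta_\eta=\dot C_\eta$. When $\nu\geq\theta$, let
$\dot B^\beta_\eta$ be a name for the set that equals $\dot C_\eta$ if the members of
the sequence are pairwise almost disjoint, and is empty otherwise.

The resulting $P$ is $\theta$-tame, $\sigma$-closed and $\aleph_2$-c.c. So it preserves
cofinalities and CH. Let $G$ be $P$-generic. Counting nice names gives
$2^{\omega_1}\leq\lambda$ in $V[G]$. We work in $V[G]$ and show:

\smallskip
\noindent $(*)$ Let $\langle C_\eta:\eta<\nu\rangle$ be a sequence of subsets of
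$\omega_1$, where $\nu<\lambda$, such that the union of any countably many of them has
uncountable complement. Suppose that either $\nu<\theta$ or the $C_\eta$ are pairwise
almost disjoint. Then some uncountable subset of $\omega_1$ is almost disjoint from
every $C_\eta$.
\smallskip

Choose in $V$ a sequence of nice names for the $C_\eta$. Fewer than $\lambda$ conditions
occur in these names and $\lambda$ is regular, so they are $P_\beta$-names for all large
$\beta$. Hence there is $\beta$ such that $\nu_\beta=\nu$ and $\dot B^\beta_\eta$ is
interpreted as $C_\eta$ for all $\eta<\nu$. Let
$$
Y=\{\xi:(\exists p\in G)\ s^p_\beta(\xi)=1\}.
$$
For each $\eta<\nu$, by (B) some $p\in G$ has $\eta\in F^p_\beta$. Then
$Y\cap C_\eta\subset dom(s^p_\beta)$ by clause (ii).

To see that $Y$ is uncountable, take $p_0\in G\cap P_\beta$ forcing that no countable
union of the $\dot B^\beta_\eta$ has countable complement. Let $p\leq p_0$ with
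$\beta\in dom(p)$, and let $\alpha<\omega_1$. There are $r\leq p\restriction\beta$ in
$P_\beta$ and $\xi>\max\{\alpha,dom(s^p_\beta)\}$ such that
$r\Vdash\xi\notin\dot B^\beta_\eta$ for all $\eta\in F^p_\beta$. Replace
$p\restriction\beta$ by $r$, and continue the stem at $\beta$ with zeros up to $\xi$ and
a $1$ at $\xi$. This is an extension of $p$ that puts $\xi$ into $Y$. So $(*)$ follows
by genericity.

We deduce that ${\frak a}_{\omega_1}=2^{\omega_1}=\lambda$. Let
$\{C_\eta:\eta<\nu\}$ be an almost disjoint family of uncountable sets, listed without
repetitions, with $\omega_1\leq\nu<\lambda$. The union of countably many members meets
any other member in a countable set, so it has uncountable complement. By $(*)$ the
family is not maximal. Thus $\lambda\leq{\frak a}_{\omega_1}\leq2^{\omega_1}\leq\lambda$.

Next we show that ${\frak b}_{\omega_1}\geq\theta$. Given $\nu<\theta$ and functions
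$f_\eta\:\omega_1\to\omega_1$ for $\eta<\nu$, let $C_\eta$ be the complement of the club
of ordinals closed under $f_\eta$. Take $Y$ as in $(*)$. For each $\eta$, all large
enough members of $Y$ are closed under $f_\eta$. So the function
$\alpha\mapsto\min(Y\setminus(\alpha+1))$ is a $<^*$-upper bound for all the $f_\eta$.

Finally we show that ${\frak b}_{\omega_1}\leq\theta$. By CH there is a one-to-one map
$c\:{}^{<\omega_1}2\to\omega_1$. For $x\in{}^{\omega_1}2$ put
$f_x(\alpha)=c(x\restriction\alpha)$. Given $h\:\omega_1\to\omega_1$ and
$\alpha<\omega_1$, the set
$$
\{x:(\forall\alpha'\geq\alpha)\ f_x(\alpha')<h(\alpha')\}
$$
is thin, so by Lemma 2 it has size less than $\theta$. As $\theta$ is regular and
greater than $\omega_1$, it follows that
$$
|\{x:f_x<^*h\}|<\theta\quad\text{for every }h. \tag{$**$}
$$
Since $2^{\omega_1}>\theta$, there is $X\subset{}^{\omega_1}2$ of size $\theta$. By
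$(**)$, the family $\{f_x:x\in X\}$ is unbounded.
\qed
\enddemo

\remark{Remark 1}
Lemma 2 is false with $\omega_2$ in place of $\theta$. Otherwise the proof of the
Theorem would give ${\frak b}_{\omega_1}=\omega_2<{\frak a}_{\omega_1}$, against Fact 4.
Its analogue for $\kappa=\omega$ or for strongly inaccessible $\kappa$ is also false,
because then every level of ${}^{<\kappa}2$ has size less than $\kappa$. For successor
cardinals above $\omega_1$ the obstacle is Lemma 1(4). There we used the countability of
the models in order to avoid taking limits of admissible conditions.

One may also ask whether ${\frak d}_{\omega_1}<{\frak a}_{\omega_1}$ is consistent. The
next Proposition shows that this fails in our model, where
${\frak d}_{\omega_1}=\lambda$.
\endremark

\proclaim{Proposition}
Assume CH. Let $\mu$ be regular, with $\omega_1<\mu<2^{\omega_1}$, and suppose that every
thin set has size less than $\mu$. Then ${\frak d}_{\omega_1}=2^{\omega_1}$.
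\endproclaim

\demo{Proof}
The argument for $(**)$ applies with $\mu$ in place of $\theta$. If $H$ is a dominating
family, then ${}^{\omega_1}2$ is the union of the sets $\{x:f_x<^*h\}$ for $h\in H$. So
$2^{\omega_1}\leq|H|\cdot\mu$, and hence $|H|=2^{\omega_1}$.
\qed
\enddemo

\remark{Remark 2}
In our model ${\frak b}_{\omega_1}$ is weakly inaccessible. We do not know whether
${\frak b}_{\omega_1}<{\frak a}_{\omega_1}$ requires large cardinals. Nor do we know
whether it is consistent with ${\frak b}_{\omega_1}=\omega_3$, the least value that
Fact 4 allows.
\endremark

\Refs
\widestnumber\key{BHZ}

\ref\key B \by J. Brendle \paper Mob families and mad families
\jour Arch. Math. Logic \vol 37 \yr 1998 \pages 183--197 \endref

\ref\key BHZ \by A. Blass, T. Hyttinen and Y. Zhang
\paper Mad families and their neighbors \paperinfo preprint \endref

\ref\key CS \by J. Cummings and S. Shelah \paper Cardinal invariants above the continuum
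\jour Ann. Pure Appl. Logic \vol 75 \yr 1995 \pages 251--268 \endref

\ref\key JS \by R. B. Jensen and R. M. Solovay
\paper Some applications of almost disjoint sets
\inbook Mathematical Logic and Foundations of Set Theory
\publ North-Holland \yr 1970 \pages 84--104 \endref

\ref\key L \by A. Landver \paper Finite combinations of Baire numbers
\paperinfo arXiv preprint, September 1992 \endref

\ref\key M \by A. W. Miller \paper Some properties of measure and category
\jour Trans. Amer. Math. Soc. \vol 266 \yr 1981 \pages 93--114 \endref

\ref\key Me \by D. A. Mej\'\i a \paper Matrix iterations with vertical support restrictions
\inbook Proceedings of the 14th and 15th Asian Logic Conferences
\publ World Scientific \yr 2019 \endref

\ref\key RS \by D. Raghavan and S. Shelah
\paper Two results on cardinal invariants at uncountable cardinals
\inbook Proceedings of the 14th and 15th Asian Logic Conferences
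\publ World Scientific \yr 2019 \endref

\ref\key S1 \by S. Shelah \paper On cardinal invariants of the continuum
\jour Contemp. Math. \vol 31 \yr 1984 \pages 183--207 \endref

\ref\key S2 \by S. Shelah
\paper Two cardinal invariants of the continuum $({\frak d}<{\frak a})$ and FS linearly
ordered iterated forcing \jour Acta Math. \vol 192 \yr 2004 \pages 187--223 \endref

\ref\key S3 \by S. Shelah \book Proper and Improper Forcing \bookinfo second edition
\publ Springer \yr 1998 \endref

\ref\key Si1 \by J. Silver
\paper The independence of Kurepa's conjecture and two-cardinal conjectures in model theory
\jour Proc. Sympos. Pure Math. \vol 13, Part I \yr 1971 \pages 383--390 \endref

\ref\key Si2 \by J. Silver
\paper The consistency of the GCH with the existence of a measurable cardinal
\jour Proc. Sympos. Pure Math. \vol 13, Part I \yr 1971 \pages 391--395 \endref

\endRefs
\enddocument
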